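\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Acoustic Operators with Quasi-Periodic Coefficients]{Spectral Properties of Acoustic Operators with Quasi-Periodic Coefficients at Low Energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H=-\nabla\cdot a(x)\nabla$ in dimension $d\ge2$, where $a$ is a uniformly elliptic quasi-periodic matrix, analytic or of Gevrey class, of arbitrary contrast. For almost every choice of frequencies and for every phase, we show that the spectrum of $H$ contains an interval $[0,\lambda_0]$ and is purely absolutely continuous on it. Each positive energy in this interval carries a Bloch wave close to a plane wave, and such waves exist for most small momenta. As a consequence, long waves follow an effective constant-coefficient evolution uniformly for all times.
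\end{abstract}

\section{Introduction}

The subject of this paper is the acoustic operator
\begin{equation}\label{H}
H=-\nabla\cdot a(x)\nabla
\end{equation}
in $L^2(\R^d)$, $d\ge2$, with a quasi-periodic matrix of coefficients
\begin{equation}\label{a}
a(x)=A(\theta+\omega x)=\sum_{n\in\Z^l}A_ne^{in\cdot\theta}e^{in\omega\cdot x}.
\end{equation}
Here $\omega=(\omega_1,\dots,\omega_l)\in(\R^d)^l$ is the collection of frequencies, $\omega x=(\omega_j\cdot x)_{j=1}^l$, $n\omega=\sum n_j\omega_j$, and $\theta\in\T^l=\R^l/2\pi\Z^l$ is the phase. The function $A$ takes values in real symmetric matrices and satisfies
\begin{equation}\label{A}
\kappa^{-1}\le A\le\kappa,\qquad \|A_n\|\le \hat Ce^{-|n|^\alpha}
\end{equation}
for some $\kappa\ge1$ and $0<\alpha\le1$, where $|n|=\max|n_j|$. Every analytic positive definite $A$ is admitted. The contrast $\kappa$ is arbitrary. The homogenized matrix $\bar a$ is defined by $\xi\cdot\bar a\xi=\inf_w\mathcal E(\xi,w)$, where $w$ runs over finitely supported sequences,
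\begin{equation}\label{hom}
\mathcal E(\xi,w)=\int_{\T^l}\overline{\Xi}\cdot A\,\Xi\,\frac{d\vartheta}{(2\pi)^l},\qquad
\Xi(\vartheta)=\xi+\sum_{n\ne0}n\omega\,w(n)e^{in\cdot\vartheta}.
\end{equation}

For periodic coefficients the bottom of the spectrum is described by Floquet theory. For quasi-periodic coefficients in dimension one it can be studied by reducibility, see Kozlov \cite{Ko2} and Eliasson \cite{E}. In higher dimensions homogenization \cite{Ko1} suggests that long waves propagate as in a uniform medium, but the known results are asymptotic. Benoit and Gloria \cite{BG} and Duerinckx, Gloria and Ruf \cite{DGR} construct approximate Bloch waves. These describe waves of length $1/\varepsilon$ up to times that are at most stretched exponential in $1/\varepsilon$. Duerinckx and Gloria \cite{DG} deduce lower bounds for the width of possible low-energy eigenfunctions. These results do not exclude eigenvalues, singular continuous spectrum, or gaps accumulating at zero. To our knowledge, even the existence of absolutely continuous spectrum near zero was open.

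More is known for Schr\"odinger operators, when the potential is small relative to the Laplacian. Karpeshina and Lee \cite{KL} found a semiaxis in the spectrum of limit-periodic polyharmonic operators in the plane. For trigonometric polynomial potentials, Karpeshina and Shterenberg \cite{KS} (in the plane) and Karpeshina, Parnovski and Shterenberg \cite{KPS} (in all dimensions, for almost all frequencies) showed that the absolutely continuous spectrum contains a semiaxis. They do not exclude singular spectrum there. See \cite{Kr,Sh} for small coupling. In \eqref{H} the oscillating part is neither small nor of lower order, so these theorems do not apply. Our results are the following.

\begin{theorem}\label{main}
Let $A$ satisfy \eqref{A}. For almost every $\omega$ there is $\lambda_0>0$ such that the following holds for every $\theta$.
\begin{enumerate}
\item The spectrum of $H$ in $[0,\lambda_0]$ is purely absolutely continuous.

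\item The spectrum of $H$ contains $[0,\lambda_0]$. For every $\lambda\in(0,\lambda_0]$ the equation $H\Psi=\lambda\Psi$ has a solution
\begin{equation}\label{bloch}
\Psi(x)=e^{ik\cdot x}\Bigl(1+\sum_{n\ne0}\phi_ne^{in\cdot(\theta+\omega x)}\Bigr)
\end{equation}
with $k\in\R^d$, $|k|\le C\lambda^{1/2}$ and $\sum_{n\ne0}|n|^2|\phi_n|\le C\lambda^{1/4}$.

\item There are a measurable set $\mathcal G_\infty\subset\R^d$ and measurable functions $\lambda_\infty(k)$, $\phi_n(k)$ on it, independent of $\theta$, such that \eqref{bloch} solves $H\Psi=\lambda_\infty(k)\Psi$ for $k\in\mathcal G_\infty$. If $B_\rho=\{|k|\le\rho\}$, then, as $\rho\to0$,
\begin{equation}\label{full}
|B_\rho\setminus\mathcal G_\infty|=O(\rho^m)\ \text{ for all }m,\qquad
\sum_{n\ne0}|n|^2\sup_{\mathcal G_\infty\cap B_\rho}|\phi_n|=O(\rho^{1/2}).
\end{equation}
Moreover, $\lambda_\infty(k)=k\cdot\bar ak+o(|k|^2)$ as $k\to0$.

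\item Put $\lambda_\infty(k)=k\cdot\bar ak$ outside $\mathcal G_\infty$. Let $h$ have a bounded, compactly supported Fourier transform, and let $h_\varepsilon(x)=\varepsilon^{d/2}h(\varepsilon x)$, $0<\varepsilon\le1$. For every bounded Borel function $\Phi$,
\begin{equation}\label{alltime}
\bigl\|\Phi(H)h_\varepsilon-\Phi\bigl(\lambda_\infty(-i\nabla)\bigr)h_\varepsilon\bigr\|_{L^2}\le C_h\,\varepsilon^{1/2}\sup|\Phi| .
\end{equation}
\end{enumerate}
\end{theorem}

With $\Phi(\lambda)=\cos(t\sqrt\lambda)$, estimate \eqref{alltime} approximates solutions of $\partial_t^2u+Hu=0$ uniformly in $t\in\R$.

The proof is a recurrent procedure in the space of momenta, one step of which resembles the ``Swiss cheese method'' of \cite{KL}. Resonant eigenvalues are not given by any formula, so one does not try to locate them. One regards a determinant as a holomorphic function of one complex variable, controls its zeros by information from the previous step, and removes small disks around them. We do this on complex lines. We then follow each isoenergetic surface through all the steps, as \cite{KL} does for curves.

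Several other tools are borrowed. The use of Cartan's estimate in multiscale analysis comes from Bourgain, Goldstein and Schlag \cite{BGS}. The separation of resonances by removing frequencies is Bourgain's \cite{B05,B07}; see also \cite{JLS}. Both were brought to continuum operators in \cite{KPS}. Passing from estimates in momentum space to absolute continuity is a form of Aubry duality, compare \cite{BJ}.

Three further points make the proof work. First, ellipticity replaces the small parameter: at zero energy only momenta very close to zero are resonant, whatever the contrast. Second, finite-volume spectral measures have densities with few oscillations. This turns weak convergence into convergence in $L^1$ and removes all singular spectrum, for each phase. Third, few translations move a strictly convex piece of an isoenergetic surface into the resonant set, and the frequencies can avoid them for all energies at once.

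The null set of excluded frequencies depends on $A$, and we make no claim about any particular $\omega$. The assumption $d\ge2$ is not needed for Part 1.

Section \ref{S2} contains the first approximation and Section \ref{S3} the recurrent step. Part 1 is proved in Section \ref{S4}. Isoenergetic surfaces are constructed in Section \ref{S5}, and Parts 2--4 are proved in Section \ref{S6}. The appendices collect what we need about semi-algebraic sets.

\section{The First Approximation}\label{S2}

\subsection{Operators $H(k)$}
It suffices to consider $\omega$ in a fixed unit cube $\Omega$. Constants $C,c$ may depend on $A$ and $\Omega$. An exponent $C$, as in $N^C$, depends only on $d$ and $l$. Scales such as $N$ and $M$ are always assumed to be sufficiently large. We put
\[
\beta=\alpha/4,\qquad \sigma=\alpha/8,\qquad \Lambda_N=\{n\in\Z^l:|n|\le N\}.
\]
We write $P_S$ for the restriction to a set $S\subset\Z^l$, $P_N=P_{\Lambda_N}$, and $\|\cdot\|$ for the $\ell^2$-norm. Thus $P_0$ is the projection onto $\delta_0$.

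On the functions $e^{in\cdot\theta}e^{i(k+n\omega)\cdot x}$ the operator $H$ acts by the matrix
\[
H(k)_{nm}=(k+n\omega)\cdot A_{n-m}(k+m\omega),\qquad n,m\in\Z^l .
\]
This is a polynomial in $k\in\C^d$ and $\omega$. Replacing $k$ by $k+n\omega$ shifts the indices by $n$. For real $k$ the matrix is Hermitian, and Parseval's identity gives
\begin{equation}\label{coerc}
\langle H(k)u,u\rangle\ge\kappa^{-1}\sum_n|k+n\omega|^2|u(n)|^2 .
\end{equation}
Let $T(k,z)=H(k)-z$. In this section $W$ is any diagonal matrix with entries in $[0,1]$.

\subsection{Local Estimates}
Let $w_N(m)=(|m|/N)^{\alpha/2}$. This function is subadditive.

\begin{definition}
A matrix $T$ is \emph{$N$-good} if, for all $u$ supported in $\Lambda_{2N}$,
\begin{equation}\label{good}
|u(0)|^2\le e^{2N^\sigma}\|P_NTu\|^2+e^{-2N^\beta}\|u\|^2 .
\end{equation}
The \emph{resonant set} $X_N=X_N(\omega,z)$ consists of all $k\in\R^d$ for which $T(k,z)$ is not $N$-good. A site $n$ is \emph{$N$-regular} for $T$ if, for all finitely supported $u$,
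\begin{equation}\label{reg}
|u(n)|\le e^{N^\sigma}\|P_{n+\Lambda_N}Tu\|+\tfrac12\max_m e^{-w_N(m-n)}|u(m)| .
\end{equation}
\end{definition}

An $N$-regular site is $N'$-regular for all $N'\ge N$. Condition \eqref{good} says that a Hermitian matrix of size at most $CN^l$, with entries of degree at most four in $(\omega,\Re z,\Im z,k)$, is non-negative. This is a sign condition on the coefficients of its characteristic polynomial. Hence $\{(\omega,z,k):k\in X_N\}$ is semi-algebraic of complexity $N^C$, in the sense of Appendix \ref{A1}.

\begin{lemma}\label{stab}
Let $T(k^0,z^0)+W$ be $N$-good, $|k^0|\le e^{N^\sigma}$, $|z^0|\le1$. If $(k,z)\in\C^{d+1}$ and $|k-k^0|+|z-z^0|\le e^{-N^\beta}$, then the site $0$ is $N$-regular for $T(k,z)+W$.
\end{lemma}

\begin{proof}
Call the two matrices $T^0$ and $T$, and let $\mu=\max_m e^{-w_N(m)}|u(m)|$. Apply \eqref{good} to $P_{2N}u$, and write
\[
P_NT^0P_{2N}u=P_NTu-P_N(T-T^0)P_{2N}u-P_NT(1-P_{2N})u .
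\]
We have $\|P_{2N}u\|\le CN^l\mu$ and $\|P_N(T-T^0)P_{2N}\|\le e^{2N^\sigma-N^\beta}$. For $|n|\le N$ and $|m|>2N$ we have $|T_{nm}|\le Ce^{2N^\sigma}|m|^2e^{-(|m|/2)^\alpha}$. Therefore $|u(0)|-e^{N^\sigma}\|P_NTu\|$ is at most
\[
CN^le^{3N^\sigma}\Bigl(e^{-N^\beta}+\sum_{|m|>2N}|m|^2e^{|m|^{\alpha/2}-(|m|/2)^\alpha}\Bigr)\mu\le\mu/2. \qedhere
\]
\end{proof}

We use this lemma, and Lemma \ref{ell} below, at other sites $n$ by replacing $k$ with $k+n\omega$ and shifting $W$.

\begin{lemma}\label{prop}
Let all sites of a set $S$ be $N$-regular for $T$. For finitely supported $u$ and every $n$,
\[
|u(n)|\le2e^{N^\sigma}\sup_{m\in S}\|P_{m+\Lambda_N}Tu\|+\sup_{m\notin S}e^{-w_N(m-n)}|u(m)| .
\]
\end{lemma}

\begin{proof}
Let $\mu=\max_me^{-w_N(m-n)}|u(m)|\ge|u(n)|$ be attained at $m_0$. If $m_0\notin S$, we are done. Otherwise \eqref{reg} at $m_0$ and subadditivity give $\mu\le e^{N^\sigma}\|P_{m_0+\Lambda_N}Tu\|+\mu/2$.
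\end{proof}

Cutting a matrix off at the boundary of a box can create new resonances. We prevent this by an absorbing term.

\begin{corollary}\label{absorb}
Let $N\le M$ and $\#\Lambda_{2M}\le e^{N^\sigma}$. Suppose that $\Im\langle Tu,u\rangle\le0$ for all finitely supported $u$, and that all sites of $S\subset\Lambda_M$ are $N$-regular for $T$. Put $\chi=P_{2M}-P_S$. Then $\tilde T=P_{2M}TP_{2M}-i\chi$ is invertible on $\ell^2(\Lambda_{2M})$, and $\|\tilde T^{-1}\|\le e^{5N^\sigma}$. If $\Im\langle Tu,u\rangle\ge0$, the same holds with $+i\chi$.
\end{corollary}

\begin{proof}
For $u$ supported in $\Lambda_{2M}$, Lemma \ref{prop} gives $\|u\|\le e^{2N^\sigma}(\|\tilde Tu\|+\|\chi u\|)$. The imaginary part of $\langle\tilde Tu,u\rangle$ gives $\|\chi u\|^2\le\|\tilde Tu\|\,\|u\|$. Hence $e^{2N^\sigma}\|\chi u\|\le\frac12\|u\|+\frac12e^{4N^\sigma}\|\tilde Tu\|$, and the bound follows.
\end{proof}

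Let $\|\zeta\|_*=\sup_n(1+|n|)^{l+1}|\zeta(n)|$. Up to a constant, this norm dominates the $\ell^1$-norm.

\begin{corollary}\label{cut}
Let $T=T(k,z)+W$ with complex $|k|\le M$, $|z|\le2$. Let $u$ be supported in $\Lambda_{2M}$, and put $\zeta=[T,P_{M/2}]u$. Then $\|\zeta\|_*\le M^C\|u\|$. If $N^4\le M$ and the sites $M/8\le|n|\le7M/8$ are $N$-regular, then
\begin{equation}\label{cutest}
\|\zeta\|_*\le M^C\bigl(e^{N^\sigma}\|(P_M-P_{M/16})Tu\|+e^{-M^{\alpha/3}}\|u\|\bigr).
\end{equation}
\end{corollary}

\begin{proof}
The first bound follows from \eqref{A}. The entry $[T,P_{M/2}]_{nm}$ vanishes unless exactly one of $n,m$ lies in $\Lambda_{M/2}$. So a column $m$ outside the shell $M/4\le|m|\le3M/4$ involves only $|n-m|\ge M/4$. These columns contribute at most $M^Ce^{-(M/4)^\alpha/2}\|u\|$. On the shell we estimate $u$ by Lemma \ref{prop}, using $(M/8N)^{\alpha/2}\ge M^{\alpha/3}$.
\end{proof}

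\subsection{The First Resonant Sets}

\begin{lemma}\label{ell}
Let $k\in\R^d$ and $D_n=(|k+n\omega|^2+W_{nn})^{1/2}$. Suppose that $D_n\ge\delta\ge e^{-N^\sigma/10}$ on $\Lambda_{2N}$ and $|z|\le\delta^2/2\kappa$. Then $T(k,z)+W$ is $N$-good.
\end{lemma}

\begin{proof}
Let $T=T(k,z)+W$, $D=\operatorname{diag}(D_n)$ and $\hat T=D^{-1}P_{2N}TP_{2N}D^{-1}$. By \eqref{coerc}, $\Re\hat T\ge1/2\kappa$. By \eqref{A}, $|\hat T_{nm}|\le Ce^{-|n-m|^\alpha}$. We use the Combes--Thomas argument. Conjugation by the weight $v(n)=e^{-c|n|^\alpha}$ changes $\hat T$ in norm by at most $C\sum_ne^{-|n|^\alpha}(e^{c|n|^\alpha}-1)$, which is less than $1/4\kappa$ for small $c$. Hence, for $u$ supported in $\Lambda_{2N}$,
\[
D_0|u(0)|\le\|vDu\|\le4\kappa\|v\hat TDu\|\le C\delta^{-1}\|P_NTu\|+Ce^{-cN^\alpha}\|Du\| .
\]
Since $D_0\ge\delta$ and $D_n\le D_0+CN$, this implies \eqref{good}.
\end{proof}

\begin{corollary}\label{first}
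If $|z|\le1$, then $X_N\subset B_{CN}$. If $|z|\le e^{-N^\sigma/5}/2\kappa$, then $X_N$ is covered by the balls of radius $e^{-N^\sigma/10}$ about the points $n\omega$, $|n|\le2N$.
\end{corollary}

\section{The Recurrent Step}\label{S3}

\subsection{Geometric Lemma}
Fix the numbers
\[
J=d+3,\quad p_1=\lceil8l/\sigma\rceil,\quad p_2=p_1^J(lJ+1)^{J-1},\quad\gamma=\frac{\sigma}{16p_2},\quad p_3=\lceil2/\gamma\rceil .
\]
An integer $p_4\ge p_3$, depending only on $d,l,\alpha$, is chosen large in the proofs of Lemmas \ref{geom1} and \ref{geom2}. Let $\eta_N=e^{-N^\gamma}$. The aim of this section is the following estimate.

\begin{theorem}\label{LDT}
For almost every $\omega$ there are $N_*$ and $\lambda_*\in(0,1]$ such that
\begin{equation}\label{ldt}
|X_N(\omega,z)\cap\mathcal L|\le\eta_N
\end{equation}
for all $N\ge N_*$, all complex $|z|\le\lambda_*$ and all lines $\mathcal L\subset\R^d$. Here $|\cdot|$ is length.
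\end{theorem}

We call $X_N$ \emph{thin} if it contains no segment of length $2\eta_N$. This follows from \eqref{ldt}, and it is a semi-algebraic condition on $(\omega,z)$ of complexity $N^C$. To each $N$ we attach the scales
\[
L_1=N^{p_4},\qquad M_i=L_i^{p_1},\qquad L_{i+1}=M_i^{lJ+1},\qquad\text{so that } M_J=N^{p_2p_4}.
\]

\begin{lemma}[Geometric Lemma]\label{geom1}
For almost every $\omega$ the following holds for all $N\ge N(\omega)$. If $|z|\le1$, $X_N(\omega,z)$ is thin and $k\in X_N$, then there is $i\le J$ such that $k+n\omega\notin X_N$ whenever $L_i\le|n|\le M_i$.
\end{lemma}

The proof is in Section \ref{pg1}.

\subsection{Complex Resonant Set}
We use Cartan's estimate \cite[Lecture 11]{Le}. Let $g$ be holomorphic in $|s-s_1|\le2eR$ with $|g|\le e^G|g(s_1)|$ there, $g(s_1)\neq0$, and let $0<\tau<1$. Then
\begin{equation}\label{cartan}
|g(s)|\ge|g(s_1)|\exp\bigl(-G\log(15e^3/\tau)\bigr)
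\end{equation}
in $|s-s_1|\le R$, outside disks whose radii have sum at most $\tau R$.

\begin{lemma}\label{cheese}
Let $N\ge N(\omega)$ and $|z|\le1$. Suppose that \eqref{ldt} holds for all lines at the scales $N$ and $\hat N=N^{p_3}$. Then, for every line $\mathcal L$,
\[
|\mathcal L\cap X_N\cap X_{M_1}\cap\dots\cap X_{M_J}|\le CN\exp(-M_1^{\sigma/2}).
\]
\end{lemma}

\begin{proof}
Assume $\Im z\ge0$; otherwise change the sign of the absorbing terms. Let $k^0\in\mathcal L\cap X_N$, let $\nu$ be a unit vector along $\mathcal L$, and put $r=e^{-N^\beta}$. Take $i$ from Lemma \ref{geom1}, and write $M=M_i$, $P=P_{L_i}$. On $\ell^2(\Lambda_{2M})$ consider
\[
T_1(s)=P_{2M}T(k^0+s\nu,z)P_{2M}-i(P_{2M}-P_M),\qquad T_0(s)=T_1(s)-iP,
\]
for complex $|s|\le r$. By Lemma \ref{stab}, the sites $L_i\le|n|\le M$ are $N$-regular for $T(k^0+s\nu,z)$. Corollary \ref{absorb} at $s=0$ and a Neumann series give $\|T_0(s)^{-1}\|\le2e^{5N^\sigma}$ in the whole disk.

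Hence $S(s)=I+iPT_0(s)^{-1}P$ is a holomorphic matrix on $\ell^2(\Lambda_{L_i})$. Its size is $m\le CM^{\sigma/8}$, and $\|S\|\le e^{6N^\sigma}$. It is invertible exactly when $T_1$ is, and then
\begin{equation}\label{BS}
S^{-1}=I-iPT_1^{-1}P,\qquad T_1^{-1}=T_0^{-1}-iT_0^{-1}PS^{-1}PT_0^{-1}.
\end{equation}

The scale $\hat N$ supplies a point where $\det S$ is not too small. Since $\#\Lambda_M\cdot\eta_{\hat N}<r/10$, there is a real $s_1$, $|s_1|\le r/20$, such that $k^0+s_1\nu+n\omega\notin X_{\hat N}$ for all $|n|\le M$. Lemma \ref{stab} and Corollary \ref{absorb} give $\|T_1(s_1)^{-1}\|\le e^{5\hat N^\sigma}$. By \eqref{BS}, $|\det S(s_1)|\ge e^{-6m\hat N^\sigma}$. Note that $\hat N\le L_1\le M^{1/8}$, so $m\hat N^\sigma\le CM^{\sigma/4}$.

Apply \eqref{cartan} to $\det S$ with $R=r/10$ and $\tau=\exp(-M^{\sigma/2})$. Outside disks of total radius $\tau r/10$ we get $|\det S|\ge\exp(-CM^{3\sigma/4})$. As $\|S^{-1}\|\le\|S\|^{m-1}/|\det S|$, formula \eqref{BS} yields
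\begin{equation}\label{T1}
\|T_1(s)^{-1}\|\le e^{M^\sigma/2}
\end{equation}
for all $s\in[-r/20,r/20]$ outside a set of length $\tau r$.

For such $s$ the matrix $T=T(k^0+s\nu,z)$ is $M$-good. Indeed, let $u$ be supported in $\Lambda_{2M}$, and let $v=P_{M/2}u$. Then $T_1v=P_{M/2}Tu+P_{2M}[T,P_{M/2}]u$. By \eqref{T1} and \eqref{cutest},
\[
|u(0)|\le\|v\|\le\tfrac12e^{M^\sigma}\|P_MTu\|+\tfrac12e^{-M^\beta}\|u\|,
\]
which implies \eqref{good}.

By Corollary \ref{first}, the set $\mathcal L\cap X_N$ is covered by $CN/r$ intervals of radius $r/20$ with centers in $X_N$. Summing over them proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LDT}]
Choose $N_*\ge N(\omega)$ large. By Corollary \ref{first}, we can choose $\lambda_*>0$ so that \eqref{ldt} holds at the finitely many scales from $N_*$ to $N_*^{4p_2p_4}$.

Let $N'$ be a larger scale, and suppose that \eqref{ldt} is known at the scales from $N_*$ to $N'-1$. Put $N=\lfloor N'^{1/(4p_2p_4)}\rfloor$. Then Lemma \ref{cheese} applies, $M_J\le N'^{1/4}$, and $M_1^{\sigma/2}\ge N'^{2\gamma}$. Let $X=X_N\cap X_{M_1}\cap\dots\cap X_{M_J}$.

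Suppose that $|k|\le CN'$ and $k+n\omega\notin X$ for all $|n|\le N'/2$. By Lemma \ref{stab}, each of these sites is regular at one of the scales $N,M_1,\dots,M_J$. So it is $M_J$-regular. Lemma \ref{prop} gives
\[
|u(0)|\le2e^{M_J^\sigma}\|P_{N'}Tu\|+e^{-(N'/2M_J)^{\alpha/2}}\|u\| ,
\]
and therefore $k\notin X_{N'}$. Thus $X_{N'}$ is covered by $CN'^l$ translates of $X$. It meets each line in a set of length at most $CN'^{l+1}e^{-N'^{2\gamma}}\le\eta_{N'}$.
\end{proof}

\subsection{Proof of the Geometric Lemma}\label{pg1}
We adapt the elimination argument of \cite{B07}. Let $\mathcal A_J$ be the set of $(\omega,b_1,\dots,b_J)$ for which there are $|z|\le1$ and $k$ such that $X_N(\omega,z)$ is thin and contains $k,k+b_1,\dots,k+b_J$. It has complexity $N^C$, and $|b_i|\le CN$ on it.

Every point of a thin set is within $\eta_N$ of its boundary. For fixed $\omega$, the section of $\mathcal A_J$ therefore lies within $C\eta_N$ of the set
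\[
\{(b_1,\dots,b_J):\ k+b_i\in\partial X_N(\omega,z)\text{ for all }i,\text{ for some }|z|\le1,\ |k|\le CN\}.
\]
This set has dimension at most $d+2+J(d-1)<Jd$. By (S3), the section has measure at most $N^C\eta_N$.

Let $\eta=\eta_N^{1/(2dJ)}$. For $i=J,\dots,1$ let $\mathcal A_{i-1}$ be the set of $(\omega,b_1,\dots,b_{i-1})$ over which the section of $\mathcal A_i$ contains a ball of radius $\eta$. By Fubini's theorem, each such step increases the measure of the sections at fixed $\omega$ by a factor of at most $C\eta^{-d}$. Since $N^C\eta_N\eta^{-dJ}<1$, the set $\mathcal A_0$ is empty.

If the conclusion of the lemma fails at the scale $N$, there are $n_i$ with $L_i\le|n_i|\le M_i$ and $(\omega,n_1\omega,\dots,n_J\omega)\in\mathcal A_J$. Let $i\ge1$ be the least index with $(\omega,n_1\omega,\dots,n_i\omega)\in\mathcal A_i$. Then $(\omega,n_i\omega)$ belongs to
\[
\bigl\{(\omega,b):(\omega,n_1\omega,\dots,n_{i-1}\omega,b)\in\mathcal A_i,\ \ (\omega,n_1\omega,\dots,n_{i-1}\omega)\notin\mathcal A_{i-1}\bigr\}.
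\]
This set has complexity $N^C$, and its sections contain no ball of radius $\eta$. By Lemma \ref{steep}, for fixed $n_1,\dots,n_{i-1}$ the corresponding frequencies have measure at most $N^C(L_i^{-1}+M_i^l\eta)$. For $i\ge2$ there are at most $CM_{i-1}^{lJ}\le CL_i/L_1$ choices of $n_1,\dots,n_{i-1}$. The total measure is at most $N^{C-p_4}$, which is below $N^{-2}$ if $p_4$ is large. The Borel--Cantelli lemma finishes the proof. \qed

\section{Absolute Continuity of the Spectrum}\label{S4}

Fix $\omega$ as in Theorem \ref{LDT} and any $\theta$. Let $K\subset\R^d$ be a cube with sides parallel to the axes, let $h(x)=\int_Ke^{ik\cdot x}dk$, and let $\mu$ be the spectral measure of $H$ and $h$. Such functions span a dense subspace. So Part 1 follows, for any $\lambda_0<\lambda_*/2$, once we show that $\mu$ is absolutely continuous on
\[
I=(-\lambda_*/2,\lambda_*/2).
\]
In this section constants may depend on $K$ and $\lambda_*$. We write $\mathcal P_\epsilon(t)=\epsilon/(\pi(t^2+\epsilon^2))$.

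\subsection{Finite-Volume Measures}
Let $M=N^4$ and $H_N(k)=P_{2M}H(k)P_{2M}$. Define a complex measure $\mu_N$ by
\begin{equation}\label{muN}
\int\frac{d\mu_N(E)}{E-z}=(2\pi)^d\sum_{|n|\le2M}e^{in\cdot\theta}\int_{K\cap(K-n\omega)}\bigl(H_N(k)-z\bigr)^{-1}_{n0}\,dk .
\end{equation}

\begin{lemma}\label{weak}
For $0<\epsilon<\lambda_*/2$ we have $\sup_I|(\mu-\mu_N)*\mathcal P_\epsilon|\le\epsilon^{-2}\eta_N^{1/4}$.
\end{lemma}

\begin{proof}
For a family of sequences $u(k)$, $k\in K$, put
\[
\mathcal Uu=\sum_ne^{in\cdot\theta}\int_Ku(k)(n)\,e^{i(k+n\omega)\cdot x}dk .
\]
Then $\|\mathcal Uu\|_{L^2}\le C(\int_K\|u(k)\|_*^2dk)^{1/2}$. If the supports of the $u(k)$ lie in a fixed box, then $H\mathcal Uu=\mathcal U(H(k)u)$.

Let $z=E\pm i\epsilon$ with $E\in I$, and let $u(k)=(H_N(k)-z)^{-1}\delta_0$, so that $\|u\|\le1/\epsilon$. The right side of \eqref{muN} is $\langle\mathcal Uu,h\rangle$. Put $v=P_{M/2}u$ and $\zeta=[T(k,z),P_{M/2}]u$. Then
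\[
T(k,z)v=\delta_0+\zeta,\qquad\|u-v\|\le\|\zeta\|/\epsilon .
\]

By Theorem \ref{LDT} and Fubini's theorem, outside a subset of $K$ of measure $CM^l\eta_N$ we have $k+n\omega\notin X_N$ for all $|n|\le M$. For these $k$, Lemma \ref{stab} and Corollary \ref{cut} give $\|\zeta\|_*\le M^Ce^{-M^{\alpha/3}}/\epsilon$. For the other $k$ we have $\|\zeta\|_*\le M^C/\epsilon$. Hence $(\int_K\|\zeta\|_*^2dk)^{1/2}\le\eta_N^{1/3}/\epsilon$.

Since $(H-z)\mathcal Uv=h+\mathcal U\zeta$, we obtain
\[
\|(H-z)^{-1}h-\mathcal Uu\|\le\epsilon^{-1}\|\mathcal U\zeta\|+\|\mathcal U(u-v)\|\le M^C\epsilon^{-2}\eta_N^{1/3}.
\]
Take the scalar product with $h$ and subtract the results for the two signs.
\end{proof}

\begin{lemma}\label{tame}
If $0<\epsilon,\epsilon'\le\eta_N^{1/20}$, then $\|\mu_N*\mathcal P_\epsilon-\mu_N*\mathcal P_{\epsilon'}\|_{L^1(I)}\le N^{-2}$.
\end{lemma}

\begin{proof}
Put $N_1=\lfloor N^{\gamma/2}\rfloor$ and $\delta=e^{-2N_1}$. Fix $n$ and all coordinates of $k$ except the first, $s$, which runs over a bounded interval. Let $\Pi(s,E)$ be the spectral projection of $H_N(k)$ at the point $E$. The measure $\mu_N$ is a sum over $n$, and an integral over the other coordinates, of bounded multiples of the measures
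\begin{equation}\label{line}
\int\sum_E\Pi(s,E)_{n0}\,\delta_E\;ds .
\end{equation}
It suffices to prove the bound $N^C\eta_{N_1}$ for each measure \eqref{line}.

The curve $\det(H_N(k)-E)=0$ has complexity $N^C$. So does the function
\[
\Pi(s,E)_{n0}=\lim_{t\to0}t\,(H_N(k)-E+t)^{-1}_{n0},
\]
by Cramer's rule and (S1). By (S1) and (S2), apart from finitely many points the curve consists of at most $N^C$ smooth arcs $E=E(s)$, each of one of the three types below. On an arc we write $w(s)=\Pi(s,E(s))_{n0}$, so that $|w|\le1$. The arc contributes the image of $w(s)ds$ under $s\mapsto E(s)$.

\emph{Type 1: $|E(s)|>3\lambda_*/4$.} The convolution of this contribution with $\mathcal P_\epsilon$ is $O(\epsilon)$ on $I$.

\emph{Type 2: $|E(s)|\le3\lambda_*/4$ and $|E'(s)|\le\delta$.} Then $E(s)$ stays within $C\delta$ of a fixed value $E_0$. Let $\psi=\Pi(s,E(s))\delta_0$, so that $\psi(0)=\|\psi\|^2$. By \eqref{A},
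\[
\|P_{N_1}T(k,E_0)P_{2N_1}\psi\|\le(C\delta+e^{-N_1^\alpha/2})\|\psi\| .
\]
If $k\notin X_{N_1}(\omega,E_0)$, then \eqref{good} gives $|w|\le\|\psi\|\le2e^{-N_1^\beta}$. By \eqref{ldt} the remaining $s$ have measure at most $\eta_{N_1}$. So the contribution has total variation at most $C\eta_{N_1}$.

\emph{Type 3: $|E'(s)|>\delta$, and the real and imaginary parts of $w/E'$ are monotone.} The contribution has a density $g$ with $\|g\|_{L^1}\le C$ and with variation at most $C/\delta$ on $\R$. Hence
\[
\|g*\mathcal P_\epsilon-g\|_{L^1}\le C\int\min(|t|/\delta,1)\,\mathcal P_\epsilon(t)\,dt\le C(\epsilon/\delta)^{1/2}\le\eta_{N_1}.
\]
The same holds for $\epsilon'$. Summing over the arcs proves the lemma.
\end{proof}

\subsection{Proof of Part 1}
Let $\epsilon_N=\eta_N^{1/20}$. We have $\epsilon_N^2\le\epsilon_{N+1}\le\epsilon_N$. Apply Lemmas \ref{weak} and \ref{tame}, at the scale $N$, to these two values. This gives
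\[
\|\mu*\mathcal P_{\epsilon_N}-\mu*\mathcal P_{\epsilon_{N+1}}\|_{L^1(I)}\le2N^{-2}.
\]
So $\mu*\mathcal P_{\epsilon_N}$ converges in $L^1(I)$. It also converges weakly to $\mu$. Therefore $\mu$ is absolutely continuous on $I$. \qed

\section{Isoenergetic Surfaces}\label{S5}

\subsection{The First Isoenergetic Surface}
We look for a solution of $T\phi=0$ concentrated at the site $0$. To remove the resonance at this site, put $T^\sharp=T(k,z)+P_0$. For a scale $M$ define
\[
\tilde T_M=P_{2M}T^\sharp P_{2M}-i(P_{2M}-P_M),\qquad\phi^M=\tilde T_M^{-1}\delta_0,\qquad F^M=1-\phi^M(0).
\]
Then $T\phi^M=F^M\delta_0$ on $\Lambda_M$. For real $k$ and $z=\lambda$, put $f^M=\Re F^M$. This is a rational function of $(\omega,k,\lambda)$ of degree at most $M^C$. Its zero set in $k$, taken where $\tilde T_M$ is invertible, is the approximate isoenergetic surface.

For almost every $\omega$ we have $|n\omega|\ge c(\omega)|n|^{-l}$ for all $n\ne0$. We assume this, together with the conclusions of Theorem \ref{LDT} and of Lemma \ref{geom2} below. Let $\rho>0$ be small, depending on $\omega$, and put
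\[
N_0=\lfloor\rho^{-\epsilon_0}\rfloor,\quad N_{j+1}=N_j^{p_3},\quad\ell_j=N_{j+1}^4,\quad R_j=N_{j+1}^{p_4},\quad r_j=\tfrac1{10}e^{-N_j^\beta}.
\]
The constant $\epsilon_0>0$ is so small that
\begin{equation}\label{eps0}
|n\omega|\ge\delta:=\rho^{1/8}\ \text{ for }0<|n|\le2R_0,\qquad\sum_{|n|\le2\ell_0}|n|^2\le\rho^{-1/8}.
\end{equation}
We write $\phi^{(j)},F_j,f_j$ for $\phi^M,F^M,f^M$ with $M=\ell_j$.

\begin{lemma}\label{init}
In the complex domain $|k|\le10\kappa\rho$, $|z|\le10\kappa^3\rho^2$,
\[
F_0=k\cdot Bk-z+O(\rho^{5/2}),\qquad\|\phi^{(0)}-\delta_0\|=O(\rho^{7/8}).
\]
Here $B$ is a matrix independent of $(k,z)$. The real form $q(\xi)=\Re\,\xi\cdot B\xi$ satisfies $\kappa^{-1}|\xi|^2\le q(\xi)\le\kappa|\xi|^2$ and tends to $\xi\cdot\bar a\xi$ as $\rho\to0$.
\end{lemma}

\begin{proof}
Let $T'$ be the restriction of $\tilde T_{\ell_0}$ to $\Lambda_{2\ell_0}\setminus\{0\}$, and let $D=\operatorname{diag}|n\omega|$ there. By \eqref{coerc} and \eqref{eps0}, $\Re D^{-1}T'D^{-1}\ge1/2\kappa$ for complex $|k|\le c\delta$, $|z|\le c\delta^2$. For $\xi\in\C^d$ put
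\[
b_n=(k+n\omega)\cdot A_n\xi,\qquad b_n'=\xi\cdot A_{-n}(k+n\omega),\qquad w=-T'^{-1}b .
\]
Then $\|Dw\|\le C|\xi|$. The quadratic form $\xi\cdot B(k,z)\xi=\xi\cdot A_0\xi+\sum b_n'w(n)$ is bounded and holomorphic in this domain. Hence $B(k,z)=B+O(|k|/\delta+|z|/\delta^2)$, where $B=B(0,0)$.

Take $\xi=k$ and put $s=k\cdot B(k,z)k-z$. Then $\tilde T_{\ell_0}(\delta_0+w)=(1+s)\delta_0$. So $\phi^{(0)}=(\delta_0+w)/(1+s)$ and $F_0=s/(1+s)$. Both estimates follow.

Now let $k=0$, $z=0$, let $\xi$ be real, and put $\chi=P_{2\ell_0}-P_{\ell_0}$. Testing the equation $T'w=-b$ against $w$ gives $\xi\cdot B\xi=\mathcal E(\xi,w)-i\|\chi w\|^2$. Thus
\[
q(\xi)=\mathcal E(\xi,w)\ge\xi\cdot\bar a\xi\ge\kappa^{-1}|\xi|^2 .
\]
Test the equation against $w-w^*$, where $w^*$ is supported in $\Lambda_{\ell_0}\setminus\{0\}$, and take real parts. The Cauchy--Schwarz inequality gives $\mathcal E(\xi,w)\le\mathcal E(\xi,w^*)$. This proves the upper bound (take $w^*=0$) and the convergence.
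\end{proof}

\subsection{Geometric Lemma}
Let $\eta_N'=\exp(-N^{\gamma/2})$. After a permutation of the coordinates, and possibly a reflection of the last one, write $k=(x,k_d)$ with $x\in\R^{d-1}$.

\begin{definition}
Let $K\subset\R^{d-1}$ be a closed cube of side $\eta_N'$ with sides parallel to the axes. Let $I$ be an open interval with $K\times I\subset B_1$. The zero set of $f^{N^4}(\cdot,\lambda)$ in $K\times I$ is an \emph{$N$-cap} at the energy $\lambda$ if it is the graph of a $C^2$ function $g$ on $K$ with $|\nabla g|\le2d$ and $\nabla^2g\le-1$.
\end{definition}

\begin{lemma}[Geometric Lemma]\label{geom2}
For almost every $\omega$ the following holds for all sufficiently large $N$. Let $\lambda\in[-1,1]$, let $X_N(\omega,\lambda)$ be thin, and let $N^{p_4}<|n|\le N^{p_3p_4}$. Then no $N$-cap $Y$ at the energy $\lambda$ satisfies $Y+n\omega\subset X_N(\omega,\lambda)$.
\end{lemma}

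The proof is in Section \ref{pg2}.

\subsection{Perturbation Formulae at the $j$-th Step}

\begin{definition}\label{nonres}
A real zero $y=(k,\lambda)$ of $f_j$ is \emph{non-resonant of order $j$} if the complex ball $U$ of radius $r_j$ about $y$ has the following properties.
\begin{enumerate}
\item[(a)] It lies in the region $\rho/3\kappa\le|k|\le3\kappa\rho$, $|z|\le5\kappa^3\rho^2$.
\item[(b)] At every point of $U$, all sites $|n|\le R_j$ are $N_j$-regular for $T^\sharp$.
\item[(c)] At real points of $U$, the first and second derivatives of $f_j-f_0$ are bounded by $(1-2^{-j})\rho^3$.
\end{enumerate}
\end{definition}

Property (b), Corollary \ref{absorb} at $y$ and a Neumann series give $\|\tilde T_{\ell_j}^{-1}\|\le2e^{5N_j^\sigma}$ in $U$. In particular, $F_j$ is holomorphic there. Lemma \ref{init}, Cauchy's estimates and (c) give, at real points of $U$,
\begin{equation}\label{deriv}
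\nabla_kf_j=\nabla q(k)+O(\rho^{3/2}),\quad\nabla_k^2f_j=\nabla^2q+O(\rho^{1/2}),\quad\partial_\lambda f_j=-1+O(\rho^{1/2}).
\end{equation}

Every real zero of $f_0$ with $\rho/2\kappa\le|k|\le2\kappa\rho$ in the domain of Lemma \ref{init} is non-resonant of order $0$. Indeed, (a) follows from that lemma. Property (b) follows from \eqref{eps0} and Lemmas \ref{ell} and \ref{stab}, with $W=P_0$.

Let $y$ be non-resonant of order $j$. We call a real zero $\hat y=(\hat k,\hat\lambda)$ of $f_j$ \emph{admissible} for $y$ if $|\hat y-y|\le r_j/2$ and
\[
\hat k+n\omega\notin X_{N_{j+1}}(\omega,\hat\lambda)\quad\text{for }R_j<|n|\le R_{j+1}.
\]

\begin{lemma}\label{step}
Let $\hat y$ be admissible for $y$. In the complex ball $U'$ of radius $3r_{j+1}$ about $\hat y$,
\begin{equation}\label{diff}
\|\phi^{(j+1)}-\phi^{(j)}\|\le\exp(-N_{j+1}^\alpha).
\end{equation}
Within $r_{j+1}$ of $\hat y$ there is a non-resonant point of order $j+1$ with momentum $\hat k$. There is also one with energy $\hat\lambda$.
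\end{lemma}

\begin{proof}
We have $U'\subset U$. In $U'$ all sites $|n|\le R_{j+1}$ are $N_{j+1}$-regular for $T^\sharp$. For $|n|\le R_j$ this follows from (b). For the other sites it follows from Lemma \ref{stab}, because $T^\sharp$ and $T$ have the same rows in $n+\Lambda_{N_{j+1}}$. As above, $\|\tilde T_{\ell_{j+1}}^{-1}\|\le2e^{5N_{j+1}^\sigma}$ in $U'$.

Let $v=P_{\ell_j/2}\phi^{(j)}$. Then $T^\sharp v=\delta_0+\zeta$ with $\zeta=[T^\sharp,P_{\ell_j/2}]\phi^{(j)}$. By \eqref{cutest} with $N=N_j$ and $M=\ell_j$,
\[
\|\zeta\|\le\exp\bigl(7N_j^\sigma-N_{j+1}^{4\alpha/3}\bigr).
\]
The absorbing terms of $\tilde T_{\ell_j}$ and $\tilde T_{\ell_{j+1}}$ vanish on $v$. So both $\phi^{(j)}-v$ and $\phi^{(j+1)}-v$ have norm at most $2e^{5N_{j+1}^\sigma}\|\zeta\|$. This proves \eqref{diff}.

By Cauchy's estimates, the first and second derivatives of $F_{j+1}-F_j$ are bounded by $Cr_{j+1}^{-2}\exp(-N_{j+1}^\alpha)\le2^{-j-1}\rho^3$ within $2r_{j+1}$ of $\hat y$. Thus (c) and \eqref{deriv} hold for $f_{j+1}$ there. Finally, $|f_{j+1}(\hat y)|\le\exp(-N_{j+1}^\alpha)$ and $|\nabla_kf_{j+1}|\ge c\rho$. So we reach a zero of $f_{j+1}$ within $r_{j+1}$ of $\hat y$ by moving either $\lambda$ alone or $k$ alone.
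\end{proof}

\begin{lemma}\label{many}
Let $y=(k,\lambda)$ be non-resonant of order $j$.
\begin{enumerate}
\item There is an admissible point with $\hat\lambda=\lambda$.
\item Let $K\ni k$ be a cube of side at most $r_j/10d$. For all $\hat k\in K$ outside a set of measure $e^{-2N_j/3}$, there is an admissible point $(\hat k,\hat\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N=N_{j+1}$. Then $f_j=f^{N^4}$, $\eta_N'\le e^{-N_j}$, and the range $R_j<|n|\le R_{j+1}$ is that of Lemma \ref{geom2}. The sets $X_N$ are thin by Theorem \ref{LDT}.

By \eqref{deriv} we can choose the last coordinate and its sign so that $\partial_{k_d}f_j\ge|\nabla_kf_j|/2d$ at real points of $U$. At a fixed energy, the zero set of $f_j$ is then locally a graph $k_d=g(x)$ with $|\nabla g|\le2d$ and $\nabla^2g\le-c/\rho\le-1$. Hence through every real zero within $r_j/2$ of $y$ there passes an $N$-cap of diameter at most $C\eta_N'$.

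(1) At the energy $\lambda$, the graph is defined over a cube of side $cr_j$ and stays within $r_j/2$ of $y$. For each $n$, consider the set of $x$ in this cube with $(x,g(x))+n\omega\in X_N(\omega,\lambda)$. It has complexity $N^C$. By Lemma \ref{geom2}, it contains no cube of side $\eta_N'$. By (S3), it has measure at most $N^C\eta_N'$. The number of values of $n$ is at most a fixed power of $N$. So the union of these sets has measure at most $e^{-2N_j/3}<(cr_j)^{d-1}$.

(2) By \eqref{deriv}, the equation $f_j=0$ defines a function $\hat\lambda(\hat k)$ on $K$ whose graph stays within $r_j/2$ of $y$. For each $n$, consider the set of $\hat k\in K$ with $\hat k+n\omega\in X_N(\omega,\hat\lambda(\hat k))$. Suppose that it contains a ball of radius $C\eta_N'$. The cap through the center lies in this ball, and $\hat\lambda$ is constant on it. This contradicts Lemma \ref{geom2}. We conclude by (S3), as before.
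\end{proof}

\subsection{Proof of the Geometric Lemma}\label{pg2}
We may fix the choice of coordinates. Write $\eta=\eta_N$ and $\eta'=\eta_N'$. If $X_N(\omega,\lambda)$ is thin, let $\mathcal B_{\omega,\lambda}$ be the set of $b\in\R^d$ such that $Y+b\subset X_N(\omega,\lambda)$ for some $N$-cap $Y$ at the energy $\lambda$. Otherwise let it be empty. These sets lie in $B_{CN}$ and form a family of complexity $N^C$.

\emph{Step 1: a fixed graph has few such translations.} Let $X_N$ be thin. Let $g$ satisfy the bounds of a cap on a cube $K$ of side $\eta'/2$, and put $m=\lceil\eta'^{-d}\rceil$. Suppose that $b^1,\dots,b^m$ are at mutual distances at least $\eta^{1/2}$, and that each of them translates the graph of $g$ into $X_N$. Write $b^i=(x^i,t^i)$ and $g_i(x)=g(x-x^i)+t^i$ for $x\in K+x^i$.

For $i\ne i'$, the set where $|g_i-g_{i'}|\le2\eta$ has measure at most $C\eta^{1/2}$. Indeed, if $|x^i-x^{i'}|\le\eta^{1/2}/8d$, then $|t^i-t^{i'}|\ge\eta^{1/2}/2$ and the set is empty. Otherwise we use $\nabla^2g\le-1$. On the convex common domain, the derivative of $g_i-g_{i'}$ in the direction of $x^i-x^{i'}$ has constant sign and modulus at least $|x^i-x^{i'}|$.

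A vertical line meets $X_N$ in at most $N^C$ intervals, each of length at most $2\eta$. Hence, for each $x$,
\[
\#\{i:x\in K+x^i\}\le N^C+\#\{i<i':|g_i(x)-g_{i'}(x)|\le2\eta\}.
\]
Integration over $|x|\le CN$ gives $m(\eta'/2)^{d-1}\le N^C+Cm^2\eta^{1/2}$. This is false for large $N$. So the translations of this graph into $X_N$ are covered by $m$ balls of radius $\eta^{1/2}$.

\emph{Step 2: a fixed energy.} Every cap contains a graph over a cube of the grid with step $\eta'/2$. Two such graphs over the same cube are equal or disjoint, since each is locally the whole zero set. Over the center of the cube they pass through isolated points of the zero set on a vertical line, so there are at most $N^C$ of them. By Step 1, $\mathcal B_{\omega,\lambda}$ is covered by $\eta'^{-C}$ balls of radius $\eta^{1/2}$. Thus every connected component of its closure has diameter at most $\eta^{1/3}$.

\emph{Step 3: all energies.} Let $\mathcal B^0_{\omega,\lambda}$ be the set of local maxima of this closure with respect to the lexicographic order. It meets every component, by compactness. It is semi-algebraic and contains no arc, so it is finite. The union of these sets over $\lambda$ has complexity $N^C$ and dimension at most $1$, which is less than $d$. The set $\mathcal B_\omega=\bigcup_\lambda\mathcal B_{\omega,\lambda}$ lies within $\eta^{1/3}$ of this union. By (S3), it has measure at most $N^C\eta^{1/3}$. So it contains no ball of radius $\eta^{1/(4d)}$.

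By Lemma \ref{steep}, the frequencies with $n\omega\in\mathcal B_\omega$ for some $N^{p_4}<|n|\le N^{p_3p_4}$ have measure at most
\[
N^C\bigl(N^{-p_4}+N^{lp_3p_4}\eta^{1/(4d)}\bigr)\le N^{-2},
\]
if $p_4$ is large. The Borel--Cantelli lemma finishes the proof. \qed

\section{Limit Eigenfunctions and Absence of Gaps}\label{S6}

\subsection{Generalized Eigenfunctions of $H$}
A \emph{chain} is a sequence of points $y_j$, where $y_0$ is non-resonant of order $0$, and $y_{j+1}$ is obtained by Lemma \ref{step} from a point admissible for $y_j$.

\begin{lemma}\label{limit}
Every chain converges to a real point $(k,\lambda)$ within $r_0$ of $y_0$. At this point $\phi^{(j)}\to\phi$, where $\phi(0)=1$ and $H(k)\phi=\lambda\phi$. Moreover, $|\phi(n)|\le c_n$ for $n\ne0$, where the numbers $c_n$ do not depend on the chain and $\sum_{n\ne0}|n|^2c_n\le C\rho^{1/2}$.
\end{lemma}

\begin{proof}
We have $|y_{j+1}-y_j|\le r_j/2+r_{j+1}$. So the limit $y$ exists, satisfies $|y-y_j|\le r_j$, and lies in all the balls $U'$ of Lemma \ref{step}. The difference in \eqref{diff} is supported in $\Lambda_{2\ell_{j+1}}$, and $\ell_{j+1}$ is a fixed power of $N_{j+1}$. Hence $\phi^{(j)}(y)$ converges in $\ell^1$ with any polynomial weight. The bound by $c_n$ follows from \eqref{diff}, Lemma \ref{init} and \eqref{eps0}.

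In the limit, $T\phi=F\delta_0$ with $F=1-\phi(0)$. Since $f_j(y_j)=0$, estimates \eqref{deriv} give $\Re F=\lim f_j(y)=0$. The number $\langle T\phi,\phi\rangle=F-|F|^2$ is real, so $\Im F=0$ as well.
\end{proof}

With $\phi_n=\phi(n)$, formula \eqref{bloch} therefore gives a solution of $H\Psi=\lambda\Psi$ for every $\theta$.

\subsection{Proof of Part 2}
Given a small $\lambda>0$, take $\rho=\lambda^{1/2}$. By Lemma \ref{init}, $f_0(\cdot,\lambda)$ is negative for $|k|=\rho/2\kappa$ and positive for $|k|=2\kappa\rho$. So there is a non-resonant point of order $0$ with energy $\lambda$. Lemmas \ref{many}(1) and \ref{step} extend it to a chain whose points all have energy $\lambda$. Lemma \ref{limit} gives the solution \eqref{bloch}.

This solution and its gradient are bounded, and $|\Psi|\ge1/2$. Multiplying it by smooth cutoffs to large balls gives a Weyl sequence. Thus $\lambda$ is in the spectrum. So is $0$, because the spectrum is closed. \qed

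\subsection{Proof of Part 3}
Let $\rho$ be a small power of $2$. Let $s_j$ be the largest power of $2$ not exceeding $r_j/10d$. We construct families of half-open dyadic cubes of side $s_j$. Each cube carries a non-resonant point of order $j$ whose momentum lies in the cube.

For $j=0$ take the cubes that meet the shell $\rho<|k|\le2\rho$. In each of them choose a point $k$ of the shell, and solve $f_0(k,\lambda)=0$ for $\lambda$ by Lemma \ref{init}. Given a cube of generation $j$, keep those subcubes of side $s_{j+1}$ that contain the momentum of an admissible point. Lemma \ref{step} provides each of them with a non-resonant point of order $j+1$.

There are at most $Cr_j^{-d}$ cubes of generation $j$. By Lemma \ref{many}(2), the measure lost at this step is at most $e^{-N_j/2}$. The total loss is at most $2e^{-N_0/2}$, which is $O(\rho^m)$ for all $m$.

Let $\mathcal G_\infty$ consist, in this shell, of the points that survive all steps. Each such $k$ determines a chain converging to a point $(k,\lambda_\infty(k))$. Lemma \ref{limit} defines $\phi_n(k)$. These functions are measurable, being limits of measurable functions. By Lemmas \ref{init} and \ref{limit}, $\lambda_\infty(k)=q(k)+O(\rho^{5/2})=k\cdot\bar ak+o(|k|^2)$. Taking the union over all small dyadic $\rho$ gives \eqref{full}. \qed

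\subsection{Proof of Part 4}
It suffices to consider small $\varepsilon$. Choose $\rho=C_h\varepsilon$ so that the Fourier transform of $h_\varepsilon$ is supported in $B_\rho$. Let $\mathcal H$ be the space of $g\in L^2(\R^d)$ whose Fourier transform vanishes outside $\mathcal G_\infty\cap B_\rho$. For $g\in\mathcal H$ put
\[
\mathcal Vg=g+\sum_{n\ne0}e^{in\cdot(\theta+\omega x)}\phi_n(-i\nabla)g .
\]
By \eqref{full}, $\mathcal V$ maps $\mathcal H$ boundedly into the Sobolev space $H^2(\R^d)$, and $\|\mathcal Vg-g\|\le C\rho^{1/2}\|g\|$. The equation for $\phi$ gives $H\mathcal V=\mathcal V\lambda_\infty(-i\nabla)$. So $\mathcal V$ intertwines the resolvents of these self-adjoint operators, and hence all their bounded Borel functions. Therefore
\[
\|\Phi(H)g-\Phi(\lambda_\infty(-i\nabla))g\|\le2C\rho^{1/2}\sup|\Phi|\,\|g\|,\qquad g\in\mathcal H.
\]
The distance from $h_\varepsilon$ to $\mathcal H$ is at most $C_h\varepsilon^{-d/2}|B_\rho\setminus\mathcal G_\infty|^{1/2}=O(\varepsilon)$. This proves \eqref{alltime}. \qed

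\appendix
\section{Appendices}

\subsection{Semi-Algebraic Sets}\label{A1}
A set has \emph{complexity} $D\ge2$ if it is a Boolean combination of at most $D$ polynomial inequalities of degree at most $D$. The complexity of a map is that of its graph. The number of variables is always bounded in terms of $d$ and $l$. We use the following standard facts. See \cite[Chapters 5, 11, 14]{BPR} for (S1) and (S2), and \cite{W} for (S3).

\begin{enumerate}
\item[(S1)] A set defined from sets of complexity $D$ by a first-order formula of bounded length has complexity $D^C$. This covers projections, boundaries, limits, derivatives and tangent spaces. A set of complexity $D$ has a cylindrical decomposition into at most $D^C$ connected smooth cells of complexity $D^C$. Over its projection to a coordinate subspace it has a section of complexity $D^C$.

\item[(S2)] Apart from finitely many points, the domain of a function of one variable of complexity $D$ splits into at most $D^C$ intervals on which the function is smooth and monotone. Consequently, a map $g$ of complexity $D$, defined on a subset $V$ of a unit cube and bounded by $R$, is differentiable almost everywhere on $V$, and $\int_V\|g'\|\le D^CR$.

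\item[(S3)] Let $Y\subset[-R,R]^p$, $R\ge1$, have complexity $D$, and let $0<\eta\le1$. If $\dim Y<p$, then the $\eta$-neighborhood of $Y$ has measure at most $(DR)^C\eta$. Applying this to $\partial Y$, we get the same bound for the measure of $Y$ itself, whenever $Y$ contains no ball of radius $\eta$.
\end{enumerate}

\subsection{Lemma \ref{steep}}
The next lemma is a version of Bourgain's lemma on steep planes \cite[Lemma 9.9]{B05}.

\begin{lemma}\label{steep}
Let $\mathcal S\subset\Omega\times B_R$ have complexity $D$. Suppose that no section $\mathcal S_\omega\subset\R^d$ contains a ball of radius $\eta$. For $2\le L\le L'$,
\[
\bigl|\{\omega:\ n\omega\in\mathcal S_\omega\text{ for some }L\le|n|\le L'\}\bigr|\le D^C(R/L+L'^l\eta).
\]
\end{lemma}

\begin{proof}
Every point of $\mathcal S_\omega$ is within $\eta$ of $\partial\mathcal S_\omega$. The set $\{(\omega,b):b\in\partial\mathcal S_\omega\}$ is a union of $D^C$ smooth cells of positive codimension. Fix one such cell $Y$. Write its normal vectors as $(\nu,\nu')\in\R^{dl}\times\R^d$. If the graph of a map $g$ lies in $Y$, then at each point of differentiability every normal vector satisfies
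\begin{equation}\label{normal}
\nu=-(g')^{\mathsf T}\nu'.
\end{equation}

Let $V$ be the set of $\omega$ over which $Y$ has a point with a nonzero normal vector satisfying $|\nu|\ge L|\nu'|/2$. By (S1), choose such points as a map $g$ on $V$. By \eqref{normal}, $\|g'\|\ge L/2$ almost everywhere on $V$. So (S2) gives $|V|\le D^CR/L$. The set $V$ does not depend on $n$.

Let $V_n$ be the set of $\omega\notin V$ for which there is $(\omega,b)\in Y$ with $|b-n\omega|\le\eta$. Its complexity is $D^C$, uniformly in $n$. Choose such points as a map $b=n\omega+\xi(\omega)$ with $|\xi|\le\eta$. For a nonzero normal vector, \eqref{normal} gives
\[
\nu=-(n_j\nu')_{j=1}^l-(\xi')^{\mathsf T}\nu' .
\]
Here $|\nu|<L|\nu'|/2$, while the first term on the right has norm at least $L|\nu'|$. Hence $\|\xi'\|\ge L/2\ge1$ almost everywhere on $V_n$, and (S2) gives $|V_n|\le D^C\eta$. Summing over $n$ and over the cells proves the lemma.
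\end{proof}

\end{document}
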